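\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\diag}{\operatorname{diag}}

\title{The Dirichlet Problem for Einstein Metrics on Arbitrary Compact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact connected manifold of dimension at least four with non-empty boundary, and let $\lambda\in\R$. We show that every continuous metric on $\partial M$ is induced by an Einstein metric with constant $\lambda$ which is smooth in the interior and continuous up to the boundary. We also obtain solutions which are smooth up to the boundary for an open set of boundary metrics whose conformal classes are $C^0$-dense. No symmetry is assumed. Both results follow from an approximation theorem: in these dimensions, every metric on a closed manifold is a uniform limit of metrics which are Einstein, with constant $\lambda$, outside finitely many disjoint convex balls of arbitrarily small total volume.
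\end{abstract}

\section{Introduction}
Let $M$ be a compact manifold with boundary, and let $\gamma$ be a Riemannian metric on $\partial M$. The Dirichlet problem for Einstein metrics asks for a metric $g$ on $M$ which induces $\gamma$ on the boundary and satisfies
\begin{equation}\label{EE}
Ric(g)=\lambda g.
\end{equation}
In dimension three, this is a form of the isometric embedding problem for surfaces. In higher dimensions, its solutions are the stationary points of the Euclidean gravitational action with fixed boundary geometry.

The general theory begins with Anderson \cite{Anderson}. He shows that, when $\pi_1(M,\partial M)=0$, the moduli space of solutions of \eqref{EE} is either empty or an infinite-dimensional manifold. He also shows that Dirichlet conditions are not elliptic. If the Brown--York tensor of the boundary is definite, the problem is nevertheless Fredholm once a loss of derivatives is allowed; see Witten \cite{Witten} and An and Anderson \cite{AA}. For the problem in which the conformal class and the mean curvature are prescribed, An and Huang prove generic non-degeneracy results in \cite{AH}. All of this theory starts from a given Einstein metric, and does not say which manifolds have one whose boundary is of the required kind.

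Existence for arbitrary data has been obtained by imposing symmetry or by weakening the equation. In \cite{Buttsworth}, Buttsworth joins any two invariant metrics on a compact homogeneous space $G/H$ by an Einstein metric on $G/H\times[0,1]$. He assumes that the isotropy summands are inequivalent, and $\lambda$ is one of his unknowns. Wang and Zhu show in \cite{WZ} that every boundary metric extends to a metric with $Ric>0$. Curvature inequalities are often flexible in this way. For instance, Lohkamp shows in \cite{Lohkamp} that metrics with $Ric<0$ are $C^0$-dense. The Einstein equation is determined and has analytic solutions, so the local modifications used for inequalities are not available for it.

In this paper, we drop all symmetry and allow any topology and any $\lambda$. We show that Einstein metrics become $C^0$-dense as soon as small convex holes are permitted. We then use this to solve the Dirichlet problem for all data with continuity up to the boundary, and for an open set of data with smoothness up to the boundary.

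The main difficulty is that the Bianchi identity forces the net force and torque on every hole to vanish, as in the work of Einstein, Infeld and Hoffmann \cite{EIH}. The linearised equations at a flat metric cannot alter these quantities. We let the holes almost touch, and we transmit an arbitrary small force and torque across each gap through the quadratic interaction of two multipoles. The use of the nonlinearity against a linear obstruction is in the spirit of the gluing theorems for the constraint equations of Czimek and Rodnianski \cite{CR} and of Mao, Oh and Tao \cite{MOT}. Like the latter authors, we use Bogovskii operators.

\section{Preliminaries and the Main Results}
Throughout, the dimension is $d=n+1\ge4$. For a symmetric $2$-tensor $h$, we write $h^T$ for its restriction to the tangent bundle of the boundary. If $\nu$ is the outward unit normal, the second fundamental form and the Brown--York tensor are
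\[
A=\tfrac12(\Lie_\nu g)^T,\qquad \Pi=(\tr A)\,g^T-A.
\]
Our main result on the Dirichlet problem is the following.

\begin{theorem}\label{MR}
Let $M$ be a compact connected manifold of dimension at least $4$ with non-empty boundary, and let $\lambda\in\R$.

(a) For every continuous metric $\gamma$ on $\partial M$, there is a continuous metric $g$ on $M$ with $g^T=\gamma$ which is smooth and satisfies \eqref{EE} in the interior.

(b) Let $\gamma$ be smooth, let $\eta>0$, and let $\mathcal O\subset\partial M$ be an open set meeting every component of $\partial M$. There are a solution $g$ of \eqref{EE}, smooth up to the boundary and with $\Pi<0$, and a positive function $u$ on $\partial M$, equal to $1$ outside $\mathcal O$, such that
\[
|u^{-1}g^T-\gamma|_\gamma<\eta .
\]
Moreover, every smooth metric sufficiently $C^5$-close to $g^T$ is induced by a solution of \eqref{EE} which is smooth up to the boundary.
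\end{theorem}

We do not decide whether \emph{every} smooth $\gamma$ has a solution which is smooth up to the boundary. Both parts of Theorem \ref{MR} come from the construction which proves the next result.

\begin{theorem}\label{AT}
Let $(X,\bar g)$ be a closed connected Riemannian manifold of dimension at least $4$, and let $\Lambda,\eta>0$. There are finitely many disjoint closed geodesic balls, of radius less than $\eta$ and total volume less than $\eta$, with the following property. For every $\lambda\in[-\Lambda,\Lambda]$, there is a smooth metric $g$ on $X$ with $|g-\bar g|_{\bar g}<\eta$ which satisfies \eqref{EE} outside the balls, and for which the balls have strictly convex boundary.
\end{theorem}

We will write \eqref{EE} as $\E(g)=0$, where
\[
\E(g)=Ric(g)-\tfrac12\scal(g)\,g+\tfrac{d-2}{2}\lambda g .
\]
The advantage of this form is that $\dv_g\E(g)=0$ for every metric $g$. We denote the H\"older norm of class $C^{k,1/2}$ by $\|\cdot\|_k$.

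Einstein metrics are analytic in harmonic coordinates \cite{DK}. We will use two results of Nomizu \cite{Nomizu} on analytic metrics. First, local Killing fields can be continued along paths. Second, a vector and a skew endomorphism at a point form the $1$-jet of a local Killing field $Y$ whenever they satisfy, at that point, the algebraic equations $\Lie_Y\nabla^jRm=0$ for all $j\ge0$.

\section{Euclidean Space}
In this section, we build the model which transmits forces between two holes. Let $g_E$ be the Euclidean metric on $\R^d$. Expand the Einstein tensor of $g_E+h$ as
\[
Lh+Q(h,h)+\cdots,
\]
with $L$ linear and $Q$ symmetric and bilinear, and let $Rm'(h)$ be the linearised curvature tensor. We say that a smooth tensor $h$ \emph{decays to order $j$} if $\partial^\alpha h=O(|x|^{-j-|\alpha|})$ for all $\alpha$.

Let $\mathfrak k$ be the space of Killing fields of $g_E$. The \emph{resultant} of a compactly supported vector field $v$ is the functional $[v]\in\mathfrak k^*$ given by $Y\mapsto\int\langle v,Y\rangle$. It records the total force and torque. If $v$ is the divergence of a symmetric tensor which has compact support, or decays to order $d+3$, then $[v]=0$.

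\begin{lemma}\label{TOOLS}
(i) Let $D\subset\R^d$ be bounded and star-shaped with respect to a ball. If $v$ is supported in $\overline D$ and $[v]=0$, there is a symmetric tensor $T$ supported in $\overline D$ with $\dv T=v$ and $\|T\|_1\le C\|v\|_0$. It depends linearly on $v$, and is smooth if $v$ is. The constant depends only on $d$, the diameter of $D$ and the radius of the ball.

(ii) Let $T$ be symmetric and divergence-free. If $T$ is supported in $B(0,r)$ and $\|T\|_1\le1$, there is a solution of $Lh=T$ with $\|h\|_3\le C_r$ and $|\partial^\alpha h|\le C_{r,\alpha}|x|^{-d-|\alpha|}$ for $|x|\ge2r$. If instead $T$ is smooth and decays to order $d+3$, there is a smooth solution which decays to order $d$. In both cases, $h$ is linear in $T$.
\end{lemma}
\begin{proof}
(i) Bogovskii's operator solves the scalar divergence equation for data of integral zero. It preserves support in $\overline D$, and it is pseudodifferential of order $-1$, so it gains one derivative in H\"older spaces \cite{CM}. Use it to solve $\partial_jF_{ij}=v_i$. Since $[v]=0$, the function $F_{ij}-F_{ji}$ has integral zero, so we can also solve $\partial_kJ_{ijk}=F_{ij}-F_{ji}$ with $J_{ijk}=-J_{jik}$. Then
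\[
T_{ij}=F_{ij}-\tfrac12\partial_k(J_{ijk}-J_{ikj}-J_{jki})
\]
is symmetric. Its divergence is $v$ because the bracket is skew in $j$ and $k$.

(ii) Let $\Gamma$ be twice the fundamental solution of $-\Delta$, and put $h=\Gamma*(T-\frac{\tr T}{d-2}g_E)$. Then $h-\frac12(\tr h)g_E=\Gamma*T$ is divergence-free, so $Lh=-\frac12\Delta(\Gamma*T)=T$. The identities
\[
T_{ij}=\partial_k(T_{ik}x_j),\qquad 2T_{ij}x_l=\partial_k(T_{ik}x_jx_l+T_{jk}x_ix_l-T_{lk}x_ix_j)
\]
show that the moments of $T$ of orders $0$ and $1$ vanish. The bounds follow from Taylor expansion of $\Gamma$ and the Schauder estimates.
\end{proof}

For any metric $g$ and any compactly supported vector field $Y$, the Einstein tensor is $L^2$-orthogonal to $\Lie_Yg$. Expand this identity at $g_E$. The linear terms give $\dv Lh=0$. The quadratic terms show that $\dv Q(h,k)$ is supported in the union of the supports of $Lh$ and $Lk$. They also give
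\begin{equation}\label{FORCE}
\int\langle\dv 2Q(h,k),Y\rangle=\frac12\int\langle Lk,\Lie_Yh\rangle
\end{equation}
if $Y$ is Killing near the support of $Lk$ and vanishes near the support of $Lh$.

Set $D_\pm=B(\pm3e_1,1)$ and $m=2d+10$.

\begin{lemma}\label{MULTI}
There are smooth symmetric tensors $U$ and $V(p)$, the latter linear in $p\in\mathfrak k^*$, which decay to order $m$ and have the following properties.

(i) $LU$ is supported in $D_-$, and $LV(p)$ is supported in $D_+$.

(ii) If $Y\in\mathfrak k$ and $\Lie_YRm'(U)=0$ on a non-empty open subset of $\R^d\setminus\overline{D_-}$, then $Y=0$.

(iii) The part of $\dv 2Q(U,V(p))$ which is supported in $D_\pm$ has resultant $\pm p$.
\end{lemma}
\begin{proof}
Write $a\odot b=a\otimes b+b\otimes a$. Since $d\ge4$, we can define
\[
\mathcal D\Phi=(e_1\partial_2-e_2\partial_1)\odot(e_3\partial_4-e_4\partial_3)\,\Phi
\]
for any function $\Phi$. This tensor is trace-free and divergence-free, so $L\mathcal D\Phi=-\frac12\mathcal D\Delta\Phi$. Also,
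\[
Rm'(\mathcal D\Phi)_{1234}=\pm\tfrac12(\partial_1^2+\partial_2^2)(\partial_3^2+\partial_4^2)\Phi .
\]
Choose affinely independent points $a_0,\dots,a_d\in D_-$ and put $\Phi_0=\sum_j\partial_1^m|x-a_j|^{2-d}$. Let $U=\mathcal D\Phi$, where $\Phi$ is smooth and equals $\Phi_0$ outside a compact subset of $D_-$.

The irreducible polynomial $|\xi|^2$ does not divide $\xi_1^m(\xi_1^2+\xi_2^2)(\xi_3^2+\xi_4^2)$. The corresponding derivative of $|x|^{2-d}$ is therefore a non-zero homogeneous function on $\R^d\setminus\{0\}$, and $|Rm'(\mathcal D\Phi_0)|$ is unbounded near each $a_j$. If $Y$ is as in (ii), analyticity shows that this norm is constant along the integral curves of $Y$ away from the poles. Hence $Y(a_j)=0$ for every $j$, and $Y=0$.

Now consider the tensors $T=\partial^\alpha(Rm')^*\Xi$, where $|\alpha|=m$, $\Xi$ is a smooth $4$-tensor compactly supported in $D_+$, and the star denotes the formal adjoint. They are divergence-free, because $Rm'$ annihilates Lie derivatives of $g_E$. The solution of $LV=T$ from Lemma \ref{TOOLS} is an $m$-th derivative of a potential, so it decays to order $m$. By \eqref{FORCE}, the resultant of $\dv2Q(U,V)$ in $D_+$ is
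\[
Y\mapsto\frac12\int\langle\Xi,\partial^\alpha\Lie_YRm'(U)\rangle .
\]
Suppose that all these functionals vanish on some $Y$. Then $\Lie_YRm'(U)$ is a polynomial on $D_+$, hence on $\R^d\setminus\overline{D_-}$. It decays, so it vanishes there, and $Y=0$ by (ii). Thus the functionals span $\mathfrak k^*$, and we obtain $V(p)$ by choosing a basis among them. The resultant in $D_-$ is $-p$ because the total resultant is zero.
\end{proof}

We now shrink this configuration. Fix $c\in(0,1)$. By Lemma \ref{TOOLS}(i), there is a smooth symmetric tensor $S(p)$, linear in $p\in\mathfrak k^*$ and supported in $B(0,2c)$, whose divergence consists of two parts, supported in $\frac c4D_\pm$ and with resultants $\pm p$. For $0<s<c/4$, let $K_\pm$ be the closed convex hull of $sD_\pm\cup\frac c4D_\pm$. Note that
\begin{equation}\label{INC}
K_\pm\subset\overline{B(\pm ce_1,c-2s)} .
\end{equation}
In the rest of this section and in the next, $C$ denotes constants depending only on $d$ and $c$, while $C_s$ may also depend on $s$.

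\begin{cor}\label{MODEL}
There are smooth tensors $U_s,V_s(p)$ which decay to order $m$, and $\hat U_s,\hat V_s(p)$ which decay to order $d$, with $V_s$ and $\hat V_s$ linear in $p$, such that outside $K_+\cup K_-$
\begin{gather*}
LU_s=LV_s(p)=0,\qquad L\hat U_s+Q(U_s,U_s)=0,\\
L\hat V_s(p)+2Q(U_s,V_s(p))=S(p).
\end{gather*}
We have $\|U_s\|_3\le Cs^{-4}$, and $|\partial^\alpha U_s|\le Cs^m|x|^{-m}$ for $|x|\ge c/4$ and $|\alpha|\le4$. The same bounds, multiplied by $s^{2-d}|p|$, hold for $V_s(p)$.
\end{cor}
\begin{proof}
Define $U_s(x)=U(x/s)$ componentwise. Rescaling both arguments of $Q$ in this way multiplies forces by $s^{d-3}$ and torques by $s^{d-2}$. Hence there is $p'$, linear in $p$ and with $|p'|\le Cs^{2-d}|p|$, such that $V_s(p)(x)=V(p')(x/s)$ produces the resultants $\pm p$. The bounds follow.

The divergences of $Q(U_s,U_s)$ and $S(p)-2Q(U_s,V_s(p))$ are supported in $K_+\cup K_-$ and have zero resultant in each of these two sets. By Lemma \ref{TOOLS}(i), both tensors become divergence-free after a change in $K_+\cup K_-$. Lemma \ref{TOOLS}(ii) then gives $\hat U_s$ and $\hat V_s(p)$.
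\end{proof}

\section{General Manifolds}
In this section, we prove a quantitative form of Theorem \ref{AT} which also allows for a boundary. Let $\delta>0$ be small, and put $R=\delta^{-1/8}$. We write $o(1)$ for quantities which tend to zero with $\delta$ when $c$ and $s$ are fixed, uniformly in all other data.

We call a closed connected manifold $(X,g_0)$ \emph{$\delta$-flat} if its injectivity radius exceeds $4R$ and
\[
\|g_0-g_E\|_{C^5(B(0,4R))}\le\delta^{9/8}
\]
in all normal coordinates. Normal charts whose centres are a bounded distance apart then differ, on bounded sets, by a Euclidean motion up to $o(1)$. We call a smooth compact connected domain $M\subset X$ $\delta$-flat if, in suitable normal coordinates at each boundary point, $M\cap B(0,4R)$ is the region above a graph of $C^2$ norm at most $\delta^{1/4}$.

A \emph{$c$-packing} is a finite family of closed sets, called \emph{bodies}, with disjoint interiors. Each body is a geodesic ball with radius in $[c,1]$, except that one may be the closure of the complement of a $\delta$-flat domain. A point where two bodies touch is a \emph{contact}. We require that
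\begin{itemize}
\item[(P1)] every point is within distance $20$ of a body;
\item[(P2)] distinct contacts are at least $c$ apart;
\item[(P3)] any two bodies which meet a ball $B(x,30)$ are joined by a chain of bodies, consecutive members of which have a contact in $B(x,1/c)$.
\end{itemize}

\begin{lemma}\label{PACK}
For every $\sigma>0$, there is $c>0$ such that the following holds for small $\delta$. Every $\delta$-flat manifold $X$ has a $c$-packing by balls of total volume at most $\sigma\operatorname{vol}(X)$. If $M\subset X$ is $\delta$-flat, there is also a $c$-packing with $\overline{X\setminus M}$ as a body.
\end{lemma}
\begin{proof}
Choose a maximal $1$-separated set of vertices in $X$, or in the second case in the set of points of $M$ at distance at least $10$ from $\partial M$. Put a ball of small radius $\rho$ at each vertex. We join any two vertices at distance at most $3$ by a once-broken geodesic. In the second case, we also join each vertex within distance $12$ of $\partial M$ to $\partial M$ by such a path, with last leg orthogonal to $\partial M$. In both cases, the break point is to lie within $1/10$ of the midpoint of the shortest path.

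Choose the paths one at a time. Only boundedly many vertices and paths are near a given one. The break points for which the new path comes within $2\rho$ of another vertex form a set of measure $O(\rho)$. Those for which its part outside the vertex balls comes within $5c$ of an earlier path form a set of measure at most $C(\rho)c$. Taking first $\rho$ and then $c$ small, we can avoid both sets.

Put a ball of radius $c$ at each break point, and fill the remainder of each leg with a string of tangent balls with radii in $[c,2c]$. The angle at each break is obtuse, so all interiors are disjoint. Properties (P1) and (P2) are clear. For (P3), join two nearby vertices by a path of bounded length in the set in which the vertices were chosen, and replace the points of the path by their nearest vertices. Finally, the balls lie within $\rho$ of the paths, so they occupy a fraction $O(\rho)$ of the volume.
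\end{proof}

Fix a $c$-packing. The \emph{hole} of a body consists of its points at distance at least $s$ from its boundary. Let $Z$ be the union of the holes, and define the seminorm
\[
\|f\|_*=\inf\{\|f'\|_1: f'=f\text{ on }X\setminus Z\}.
\]
At each contact $z$, fix normal coordinates in which $e_1$ is orthogonal to the two boundaries. By \eqref{INC}, the sets $K_\pm$ lie in the two adjacent holes when $\delta$ is small. Let $S_z(p)$ be the tensor $S(p)$ in this chart. For a family $p=(p_z)$, put $|p|=\max|p_z|$ and $\mathbf S(p)=\sum_zS_z(p_z)$.

Let $L_0$ and $Q_0$ be the linear and quadratic parts of $\E$ at $g_0$. We assume $|\lambda|\le\delta^3$, so in each normal chart their coefficients differ from those of $L$ and $Q$ by $O(\delta^{9/8})$. Let $\chi_R(x)=\chi(x/R)$, where $\chi$ is a fixed cut-off function equal to $1$ on $B(0,1)$ and supported in $B(0,2)$.

The next lemma says that the tensors $S_z$ are the only obstruction to solving the linearised equation outside the holes. It is important that its constant does not depend on $s$.

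\begin{lemma}\label{LIN}
Let $f$ be a symmetric tensor with $\|f\|_1\le1$ and $\dv_{g_0}f=v+w$, where $v$ is supported in $Z$ and $\|w\|_0\le\delta^{1/2}$. There are $h$ and $p$ with
\[
\|h\|_3\le C\log R,\qquad |p|\le C,\qquad \|L_0h+\mathbf S(p)-f\|_*=o(1).
\]
\end{lemma}
\begin{proof}
Let $(\psi_a)$ be a partition of unity with bounded derivatives, subordinate to unit balls $B(x_a,1)$ of bounded overlap. The fields
\[
u_{ab}=f(\psi_b\nabla\psi_a-\psi_a\nabla\psi_b,\cdot)
\]
are skew in $a$ and $b$, and $\sum_bu_{ab}=f(\nabla\psi_a,\cdot)$. For each overlapping pair $a<b$, work in the chart at $x_a$. By (P1), there is a smooth field $u'_{ab}$ of bounded norm, supported in the part of one hole which lies in $B(x_a,25)$, with $[u'_{ab}]=[u_{ab}]$. Use Lemma \ref{TOOLS}(i) to solve $\dv T_{ab}=u_{ab}-u'_{ab}$ in $B(x_a,25)$, and set $T_{ba}=-T_{ab}$. Then
\[
f_a=\psi_af-\sum_bT_{ab}\qquad\text{satisfies}\qquad\sum_af_a=f .
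\]

In the chart at $x_a$, the Euclidean divergence of $f_a$ has the form $\sum_jv_j+o(1)$, where $v_j$ is supported in the part of the $j$-th hole which lies in $B(x_a,30)$. We have $\|v_j\|_0\le C$ independently of $s$, since $v$ vanishes on the boundary of every hole. Also, $\sum_j[v_j]=o(1)$ because $f_a$ has compact support.

Subtracting $S_z(p)$ moves the resultant $p$ between the two holes at $z$, up to an error $o(1)|p|$ from the change of chart. By (P3), we can move all the resultants to a single hole. Thus there are bounded $p_{az}$, for contacts in $B(x_a,1/c)$, such that the divergence of $f_a-\sum_zS_z(p_{az})$ is $o(1)$ plus a sum of bounded fields, each supported in one hole and with resultant $o(1)$. Changing the error term, we can make these resultants zero.

The part of a hole in a ball of bounded radius lies in a subset of that hole to which Lemma \ref{TOOLS}(i) applies with a uniform constant. We can therefore remove these fields by subtracting tensors supported in $Z$. The remaining divergence is $o(1)$ and has zero resultant, so we remove it with a tensor of size $o(1)$. The result is a tensor $T_a$, divergence-free in the chart and with $\|T_a\|_1\le C$, such that
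\[
T_a=f_a-\sum_zS_z(p_{az})+o(1)\quad\text{on }X\setminus Z .
\]
Here the error is measured in $\|\cdot\|_1$, and all terms are supported in $B(x_a,C)$.

Solve $Lh_a=T_a$ by Lemma \ref{TOOLS}(ii). Put $h=\sum_a\chi_Rh_a$, each term being defined in its own chart, and $p_z=\sum_ap_{az}$. Summing the bounds $C(1+|x|)^{-d}$ over the centres within distance $2R$ gives $\|h\|_3\le C\log R$. Each cut-off produces an error $O(R^{-d-2})$, and $O(R^d)$ of these errors meet at any point. Replacing $L$ by $L_0$ costs $O(\delta^{9/8}\log R)$. The total error is $o(1)$.
\end{proof}

\begin{theorem}\label{QT}
Fix $c$, then a sufficiently small $s$, and then a sufficiently small $\delta$. Let $(X,g_0)$ be $\delta$-flat with a $c$-packing, and suppose that $|\lambda|\le\delta^3$ and $\|\E(g_0)\|_*\le\delta^3$. Then there is a metric $g$ with $\|g-g_0\|_{C^3}\le C_s\delta$ which, on $X\setminus Z$, is smooth, satisfies \eqref{EE}, and has no non-zero local Killing fields.
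\end{theorem}
\begin{proof}
We first construct an approximate solution. Multiply the tensors of Corollary \ref{MODEL} by $\chi_R$, place a copy in the chart at each contact $z$ with parameter $p_z$, and sum over $z$. Call the results $\mathbf U$, $\hat{\mathbf U}$, $\mathbf V(p)$ and $\hat{\mathbf V}(p)$. For $|p|\le1$, we have
\begin{gather}
\|\mathbf U\|_3\le Cs^{-4},\quad\|\mathbf V(p)\|_3\le Cs^{-d-2},\quad\|\hat{\mathbf U}\|_3+\|\hat{\mathbf V}(p)\|_3\le C_s\log R,\label{E1}\\
\|L_0\mathbf U\|_*+\|L_0\mathbf V(p)\|_*\le C_s(R^{d-m}+\delta^{9/8})=o(1)\delta,\label{E2}\\
\|L_0\hat{\mathbf U}+Q_0(\mathbf U,\mathbf U)\|_*\le Cs^{m-4}+o(1),\label{E3}\\
\|L_0\hat{\mathbf V}(p)+2Q_0(\mathbf U,\mathbf V(p))-\mathbf S(p)\|_*\le Cs^{m-d-2}+o(1).\label{E4}
\end{gather}
Indeed, the terms which involve a single contact cancel outside $Z$ by Corollary \ref{MODEL}, up to errors from the cut-off and from $g_0-g_E$. These are summed as at the end of the last proof. The remaining terms in \eqref{E3} and \eqref{E4} involve two different contacts. By (P2), a ball of radius $c/8$ comes within $c/4$ of at most one contact. On such a ball, the terms of $\mathbf U$ and $\mathbf V(p)$ from all the other contacts have norms with sums at most $Cs^m$ and $Cs^{m+2-d}$, respectively. Multiplying these by the bounds in \eqref{E1} gives the stated powers of $s$.

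Put $g_1=g_0+\delta\mathbf U+\delta^2\hat{\mathbf U}$. The map $\E:C^{3,1/2}\to C^{1,1/2}$ has uniformly bounded derivatives near $g_0$. By Taylor's theorem and \eqref{E1}--\eqref{E3},
\[
\omega_1:=\|\E(g_1)\|_*\le Cs^{m-4}\delta^2 .
\]

We now correct the error. Suppose that $\|g-g_1\|_3\le s^{d+3}\delta$ and $\omega:=\|\E(g)\|_*\le\omega_1$. Choose $f$ equal to $-\E(g)$ outside $Z$, with $\|f\|_1\le2\omega$. By the Bianchi identity, $\dv_gf$ is supported in $Z$, and it differs from $\dv_{g_0}f$ by at most $C_s\delta\omega$ in $\|\cdot\|_0$. Lemma \ref{LIN} therefore gives $h$ and $p$ with
\[
\|h\|_3\le C\omega\log R,\qquad|p|\le C\omega,\qquad\|L_0h+\mathbf S(p)-f\|_*=o(1)\omega .
\]
Define $k=h+\delta^{-1}\mathbf V(p)+\hat{\mathbf V}(p)$. Since $m=2d+10$,
\begin{equation}\label{STEP}
\|k\|_3\le Cs^{-d-2}\delta^{-1}\omega\le Cs^{d+4}\delta .
\end{equation}
Expanding the derivative of $\E$ at $g_1$ gives
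\[
D\E_{g_1}k=L_0h+\delta^{-1}L_0\mathbf V(p)+L_0\hat{\mathbf V}(p)+2Q_0(\mathbf U,\mathbf V(p))+O(C_s\omega\delta\log R).
\]
By \eqref{E2} and \eqref{E4}, this differs from $f$ by at most $(Cs^{m-d-2}+o(1))\omega$ in $\|\cdot\|_*$. Hence
\begin{align*}
\|\E(g+k)\|_*&\le(Cs^{m-d-2}+o(1))\omega+C(\|g-g_1\|_3+\|k\|_3)\|k\|_3\\
&\le(Cs+o(1))\omega\le\omega/2 .
\end{align*}
Iterate this step, starting at $g_1$. By \eqref{STEP}, the corrections have total norm at most $Cs^{d+4}\delta<s^{d+3}\delta$, so the iteration can be continued indefinitely. Its limit $g$ satisfies \eqref{EE} outside $Z$, and $\|g-g_0\|_3\le C_s\delta$.

Next, we rule out Killing fields. The ball of radius $s/2$ about a contact misses $Z$. For $\delta$ small in terms of $s$, the components of $g$ there satisfy
\[
g(sx)=g_E+\delta\,(U(x)+O(s))\quad\text{in }C^{3,1/2}(B(0,1/2)).
\]
Suppose that these rescaled metrics had non-zero Killing fields along a sequence with $s,\delta\to0$. Normalise the fields by their $1$-jets at the origin. A subsequence converges in $C^1$ to a non-zero $Y\in\mathfrak k$. The curvature tensors, divided by $\delta$, converge in $C^1$ to $Rm'(U)$. Thus $\Lie_YRm'(U)=0$, which contradicts Lemma \ref{MULTI}(ii). Since $X\setminus Z$ is connected, continuation along paths excludes local Killing fields everywhere in it.

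Finally, $g$ is smooth in the harmonic atlas of $X\setminus Z$, which is $C^4$-compatible with the given atlas. Approximate the identity, in the strong $C^4$ topology, by a smooth diffeomorphism between these two structures, and extend it by the identity on $Z$. The pull-back of $g$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AT}]
Choose $c$ by Lemma \ref{PACK} with $\sigma\operatorname{vol}(X,\bar g)<\eta$, and then choose $s$ and $\delta$. For small $\varepsilon$, Theorem \ref{QT} applies to $g_0=\varepsilon^{-2}\bar g$ and the constant $\varepsilon^2\lambda$, with the same packing for all $|\lambda|\le\Lambda$. Increase the radius of each hole by $s/2$, and smooth the metric inside the resulting disjoint balls. These are geodesic balls of $g_0$ with radii in $[c/2,1]$, and the metric is $O(C_s\delta)$-close to $g_0$ in $C^3$. So they are strictly convex when $\delta$ is small. Multiplying the metric by $\varepsilon^2$ completes the proof.
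\end{proof}

\section{The Dirichlet Problem}
We begin with part (a) of Theorem \ref{MR}. We use the Nash--Kuiper theorem for a Riemannian target; see \cite{Nash,Kuiper} and \cite[\S2.4.9]{Gromov}. Let $F_0$ be a smooth embedding of a closed manifold in a Riemannian manifold $(\Omega,\hat g)$ of larger dimension, and let $\gamma>F_0^*\hat g$ be a continuous metric. Then there are smooth embeddings $F_k$ which converge in $C^1$ to an embedding $F$ with $F^*\hat g=\gamma$. Each $F_k$ is obtained from $F_0$ by finitely many corrugations, and is isotopic to $F_0$, as one sees by scaling their amplitudes to zero one at a time.

\begin{proof}[Proof of Theorem \ref{MR}(a)]
Let $X$ be the double of $M$, with any metric $\bar g$. Theorem \ref{AT} gives a fixed family of balls, with complement $\Omega$, and metrics $g_\mu\le2\bar g$ with $Ric(g_\mu)=\mu g_\mu$ on $\Omega$, for all $|\mu|\le1$. A diffeomorphism of $X$ moves the balls into the interior of the second copy of $M$, so there is an embedding $\iota:M\to\Omega$.

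For small $\tau>0$, the metric $\hat g=\tau^2g_{\tau^2\lambda}$ satisfies \eqref{EE} on $\Omega$, and $(\iota^*\hat g)^T<\gamma$. Apply the Nash--Kuiper theorem to $\iota|_{\partial M}$. By the isotopy extension theorem, each $F_k$ extends to an embedding of $M$. For large $k$, the embeddings $F_k$ and $F$ differ by a $C^1$ diffeomorphism of $\Omega$, so $F$ extends to a $C^1$ embedding $\Psi:M\to\Omega$. Approximating $\Psi$ in the strong $C^1$ topology of the interior, we may assume that it is smooth there. Then $g=\Psi^*\hat g$ is the required metric.
\end{proof}

Part (b) takes four steps. We make $\Pi$ negative on a perforated copy of $M$, join the holes to the boundary, reformulate the Dirichlet problem as an elliptic system, and remove the kernel of that system. The first step uses the Kasner metrics, which are the solutions with $\lambda=0$ of the torus problem in \cite[Section 3]{Buttsworth}.

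\begin{lemma}\label{COLLAR}
Let $\gamma$ be smooth and $\eta>0$. There are disjoint closed balls $B_j$ in the interior of $M$, at least as many as $\partial M$ has components, and a solution $g$ of \eqref{EE} without local Killing fields on a neighbourhood of $M_1=M\setminus\bigcup\operatorname{int}B_j$, such that

(i) $\Pi<0$ and $|g^T-\gamma|_\gamma<\eta$ on $\partial M$;

(ii) $A<0$ on each $\partial B_j$, and $B_j$ is a ball in coordinates in which $g|_{\partial B_j}$ is within a factor $1+\eta$ of the round metric;

(iii) the first Dirichlet eigenvalue of $(M_1,g)$ exceeds $\lambda$.
\end{lemma}
\begin{proof}
We need a $\gamma$-symmetric endomorphism $P$ of $T\partial M$ with $\tr P=\tr P^2=1$ and all eigenvalues less than $1$. If $n=3$, there is a unit vector field $v$, and we take $P=\frac23I-v\otimes v$. If $n\ge4$, the multiples of the matrices $v\otimes v-\frac1nI$, $|v|=1$, form a cone of codimension $\frac12n(n-1)-1>n$ among the trace-free symmetric matrices. A generic trace-free section $P_0$ avoids this cone. Then $P=\frac1nI+\sqrt{(n-1)/n}\,P_0/|P_0|$ is never a projection of rank one, so it has the required properties.

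Put $\kappa=\delta^{3/4}$ and $t_0=\delta^{-2}$. Define $b:\R\to\R$ by
\[
b(0)=0,\qquad b'(t)=\frac{\kappa\,\psi(t)}{1+\kappa t}.
\]
Here $\psi$ equals $1$ on $[-\frac1{4\kappa},t_0]$, vanishes outside $[-\frac1{2\kappa},2t_0]$, and is a rescaling of a fixed function on each of the two remaining intervals. For a constant matrix $P$, the metric $dt^2+\langle e^{2b(t)P}dy,dy\rangle$ on $\R^d$ has Ricci endomorphism
\[
-(b''+b'^2)\diag(1,P).
\]
This vanishes on $[-\frac1{4\kappa},t_0]$, and it is $O(\delta^4)$, together with its derivatives, for $t\ge t_0$. Since $|b^{(k)}|\le C_k\kappa^k$ for $k\ge1$, these metrics have uniformly bounded geometry at the scale $1/\kappa$. In normal coordinates of radius $4R$, they therefore differ from $g_E$ by $O(\kappa^2R^2)=O(\delta^{5/4})$, and $\{t=0\}$ is a graph of $C^2$ norm $O(\kappa R^2)=O(\delta^{1/2})$.

Let $\gamma_t=\gamma(e^{2b(t)P}\cdot,\cdot)$. Take two copies of $M$ with metrics which are products near the boundary and induce $\gamma_{\pm2t_0}$. Scale them by $\varepsilon^{-2}$, and join them by the cylinder $\partial M\times[-2t_0,2t_0]$ with the metric $dt^2+\varepsilon^{-2}\gamma_t$. This gives a closed manifold $(X,g_0)$, and we identify $M$ with the side $t\ge0$.

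Let $\varepsilon\to0$ with $\delta$ fixed. Every pointed limit of $(X,g_0)$ is Euclidean or one of the models above, and the convergence is smooth. So for small $\varepsilon$, both $X$ and $M$ are $\delta$-flat. Take a $c$-packing with $\overline{X\setminus M}$ as a body. The region $t\le-\frac1{4\kappa}$ lies deep inside its hole, so $\|\E(g_0)\|_*\le\delta^3$ for the constant $\varepsilon^2\lambda$. Apply Theorem \ref{QT}, and let the $B_j$ be the round holes with their radii increased by $s/2$.

On $\partial M$, the outward normal of $g_0$ is $-\partial_t$. For the new metric, we get
\[
\Pi=-\kappa(I-P)+O(C_s\delta)<0 .
\]
The rest of (i) and (ii) follows from $\|g-g_0\|_{C^3}\le C_s\delta$. By (P1) and the Poincar\'e inequality, the first Dirichlet eigenvalue of $M_1$ is bounded below in terms of $c$ and $d$, so it exceeds $\varepsilon^2\lambda$. It remains to multiply the metric by $\varepsilon^2$.
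\end{proof}

The next lemma uses the neck of Gromov and Lawson \cite{GL}; compare \cite{Sha}.

\begin{lemma}\label{NECK}
There is a smooth domain $M_2\subset M_1$ with $\Pi<0$, each boundary component of which contains a point where $A<0$. There are also a diffeomorphism $\Psi:M\to M_2$ and a positive function $u$, equal to $1$ outside $\mathcal O$, with $|u^{-1}(\Psi^*g)^T-\gamma|_\gamma=O(\eta)$.
\end{lemma}
\begin{proof}
Join the spheres $\partial B_j$ to $\mathcal O$ by disjoint arcs in $M_1$, one for each sphere, which meet the boundary orthogonally and only at their ends. Use every component of $\partial M$ at least once. Near one arc, choose coordinates $(y,z)\in\R^n\times\R$ in which $M_1=\{0\le z\le\ell\}$, the arc is $\{y=0\}$, and $g=g_E$ along the arc. We remove a thin solid of revolution about the arc.

Its profile curve starts in $\{z=0\}$ at a small radius $r=|y|$, with $\dot r=-\cos\theta$, $\dot z=\sin\theta$ and initially $\theta=0$. The Euclidean principal curvatures of the removed solid are $\mu=\sin\theta/r$, with multiplicity $n-1$, and $-\dot\theta$. Suppose that $0\le\dot\theta\le\mu/2+\tau$. Since $n\ge3$, any $n-1$ of these curvatures have sum at least $\mu/2-\tau$.

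In passing from $g_E$ to $g$, the metric changes by $O(r)$. The Christoffel symbols contribute the second fundamental form of the old boundary at the end of the arc, up to $O(\sin\theta+r+z)$. Hence the new boundary satisfies
\[
-\Pi\ge\frac{\sin\theta}{2r}+c_0-C_0(\sin\theta+r+z+\tau),
\]
where $c_0,C_0>0$ do not depend on the profile. This is positive when $r$, $z$ and $\tau$ are small.

Use $\dot\theta\le\tau$ to reach a small positive angle, and continue straight until $r$ equals some much smaller $r_1$. Then use $\dot\theta=\mu/2$, which keeps $\sqrt r\sin\theta$ constant. The angle reaches $\pi/2$ at a positive radius, after a gain in height of at most $2r_1$. We smooth the transitions by decreasing $\dot\theta$ near them. Use the same profile at $z=\ell$, and join the two by a cylinder. On the cylinder, $-\Pi\ge(n-2)/r-C_0>0$. Doing this for every arc defines $M_2$.

By Lemma \ref{COLLAR}(ii), we can identify $B_j$ with a round ball so that the identification of the boundaries has distortion $1+O(\eta)$ and is isometric at the end of the arc. We choose $y$ there to be normal coordinates on the round sphere. The rotations of $y$ then extend to a neighbourhood of the arc and of $B_j$. Our construction replaces a small coordinate disc in $\mathcal O$ by a disc whose metric is within a factor $1+O(\eta)$ of a rotationally symmetric one which is flat near the rim. The latter metric is conformal to that of the coordinate disc, by a radial diffeomorphism equal to the identity near the rim. Pushing the removed region back equivariantly gives a diffeomorphism $M\to M_2$ which is radial on these discs. Any two such radial maps are isotopic, so we can choose $\Psi$ to restrict to the conformal one.
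\end{proof}

We now fix an Einstein metric $g$ on a compact connected manifold $N$ with boundary. We assume that $\Pi$ is definite and that the first Dirichlet eigenvalue exceeds $\lambda$. Let $\beta h=-\dv h+\frac12\nabla\tr h$ be the Bianchi operator of $g$. Since
\begin{equation}\label{GAUGE}
\beta\Lie_Yg=\nabla^*\nabla Y-\lambda Y ,
\end{equation}
Kato's inequality shows that $Y\mapsto\beta\Lie_Yg$ is injective on fields which vanish on $\partial N$. Using primes for linearisations, define
\[
\mathcal K(N)=\{h: Ric'(h)=\lambda h,\ \beta h=0,\ h^T=0\}.
\]
The next lemma is a version of the Fredholm property discussed in \cite{Witten,AA}. We include a proof in the form that we need.

\begin{lemma}\label{IFT}
The space $\mathcal K(N)$ is the kernel of an elliptic boundary value problem. If it is zero, every smooth metric $\gamma$ sufficiently $C^5$-close to $g^T$ is induced by a smooth solution of \eqref{EE} on $N$.
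\end{lemma}
\begin{proof}
For $\tilde g$ near $g$ in $C^{3,1/2}$, define $\phi$ by $dv_{\tilde g^T}=e^{n\phi}dv_\gamma$. Consider the equation
\[
Ric(\tilde g)-\lambda\tilde g+\tfrac12\Lie_{\beta\tilde g}\,\tilde g=0
\]
with the boundary conditions
\begin{gather*}
\beta\tilde g=0,\qquad \tilde g^T\text{ is conformal to }\gamma,\\
e^{2\phi}\big((\tr\tilde A)^2-|\tilde A|^2+(n-1)\lambda\big)=\scal(\gamma)-\phi .
\end{gather*}
Suppose that $\tilde g$ is a solution. Apply the Bianchi operator of $\tilde g$ to the interior equation. The injectivity of \eqref{GAUGE} persists for nearby metrics, so $\beta\tilde g=0$, and $\tilde g$ is Einstein. By the Gauss equation, the last boundary condition now says that $e^{2\phi}\scal(e^{2\phi}\gamma)=\scal(\gamma)-\phi$, that is,
\[
2(n-1)\Delta_\gamma\phi+(n-1)(n-2)|\nabla\phi|^2=\phi .
\]
The maximum principle gives $\phi=0$, so $\tilde g^T=\gamma$. The linearisation of this argument shows that the kernel of the system at $(g,g^T)$ is $\mathcal K(N)$.

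The interior operator has principal part $\frac12\nabla^*\nabla$. To check the Lopatinski--Shapiro condition, take $h=\hat he^{\zeta\cdot x}$ on the half-space $x_0\ge0$, where $\zeta=(-|\xi|,i\xi)$ and $\xi\ne0$. The first two boundary conditions read $\hat h\zeta=\frac12(\tr\hat h)\zeta$ and $\hat h^T=aI$. The tangential components of the first determine the $\hat h_{0j}$, and its normal component then gives $(n-1)a=0$. It follows that $\hat h=b\,\zeta\odot e_0$ for some $b$, and $A'(h)=\pm b\,\xi\otimes\xi$. The principal part of the last condition is $2\langle\Pi,A'(h)\rangle=\pm2b\,\Pi(\xi,\xi)$, so $b=0$.

The system stays elliptic as we deform the coefficient $\Pi$ linearly to $\pm g^T$. At the end of this deformation, it has the principal part of the problem with prescribed conformal class and mean curvature, whose index is zero by \cite[Proposition 3.1]{Anderson}. If $\mathcal K(N)=0$, the implicit function theorem therefore gives a solution for each $\gamma$ near $g^T$ in $C^{4,1/2}$. It is smooth when $\gamma$ is, by elliptic regularity.
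\end{proof}

We remove the kernel by moving the boundary, as An and Huang do in \cite{AH} for other boundary conditions. The role of local Killing fields is the one noted in \cite[Remark 2.6]{Anderson}.

\begin{lemma}\label{KER}
Suppose in addition that $g$ extends to an Einstein metric without local Killing fields on a neighbourhood of $N$. Let $f\ge0$ be a smooth function on $\partial N$ which is supported where $A$ is definite and does not vanish identically on any component. Let $F_t$ be the flow of a vector field $W$ which equals $-f\nu$ on $\partial N$. Then $\mathcal K(F_t(N))=0$ for all small $t>0$.
\end{lemma}
\begin{proof}
Suppose that $0\ne h_t\in\mathcal K(F_t(N))$ along a sequence $t\to0^+$. After normalising and passing to a subsequence, elliptic estimates show that $F_t^*h_t$ converges smoothly to a non-zero $h\in\mathcal K(N)$. Write $A'=A'(h)$. The linearised Gauss equation gives
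\begin{equation}\label{LG}
\langle\Pi,A'\rangle=0 .
\end{equation}

We first show that $A'=0$ where $f>0$. The first variation of the functional
\[
\int_N(\scal-(d-2)\lambda)+2\int_{\partial N}\tr A
\]
in a direction $k$ is $-\int_N\langle\E,k\rangle+\int_{\partial N}\langle\Theta,k^T\rangle$, where $\Theta=\Pi^{ij}dv$. By the symmetry of the second variation, $\int_{\partial N}\langle\Theta'(k_1),k_2^T\rangle$ is symmetric in solutions $k_1,k_2$ of the linearised Einstein equation. Hence
\begin{equation}\label{GREEN}
\int_{\partial N}\langle\Theta'(h),k^T\rangle=0
\end{equation}
for every such solution $k$, and $\Theta'(h)=((\tr A')g^T-A')\,dv$. The same holds for $h_t$ on $F_t(N)\subset N$. Take $k=h$ there, pull back by $F_t$, divide by $t$ and pass to the limit. This shows that \eqref{GREEN} also holds for $k=\Lie_Wh$.

If $\nu_\tau$ is the normal of $g+\tau h$, then $W=-f\nu_\tau+f(\nu_\tau-\nu)$ on the boundary. Differentiating $(\Lie_W(g+\tau h))^T$ at $\tau=0$ gives
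\[
(\Lie_Wh)^T=-2fA'+(\Lie_{f\nu'}g)^T .
\]
The last term contributes nothing, by \eqref{GREEN}. Therefore
\[
\int_{\partial N}f\big((\tr A')^2-|A'|^2\big)=0 .
\]
The quadratic form $B\mapsto(\tr B)^2-|B|^2$ is non-degenerate with exactly one positive direction, and it is positive on definite tensors. By \eqref{LG}, $A'$ is orthogonal to $A$ for this form. Where $f>0$, the integrand is thus negative unless $A'=0$. This proves the claim.

Next, we record a continuation property. Suppose that $k$ is analytic on a connected open set, and $k=\Lie_Yg$ on a non-empty open subset. Then $Y$ extends uniquely to a solution on the whole set. Indeed, the equations $\Lie_Y\nabla^jRm=(\nabla^jRm)'(k)$ are algebraic in $Y$ and the skew part of $\nabla Y$. By Nomizu's result, their homogeneous version has only the zero solution at each point. Near any point, finitely many of them therefore express every local solution $Y$ by a single analytic formula. So the set of points near which a solution exists is closed as well as open, and the local solutions agree.

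Near a boundary point where $f>0$, subtract from $h$ a Lie derivative along a field which vanishes on $\partial N$, so that the result $h_1$ has no normal components in a collar. Since $h^T=0$ and $A'=0$, the tensor $h_1$ vanishes with its first derivatives on this part of the boundary. Extend it by zero to a small ball crossing the boundary. It still solves the linearised equation weakly. Solve $\beta\Lie_{Y_1}g=\beta h_1$ on the ball. Then $h_1-\Lie_{Y_1}g$ solves an elliptic system with analytic coefficients, so it is analytic, and outside $N$ it equals $-\Lie_{Y_1}g$. By continuation, $h_1$ is the Lie derivative of $g$ along a field which vanishes outside $N$.

The tensor $h$ is analytic in the interior of $N$. A second continuation gives $h=\Lie_Yg$ throughout the interior. The pair $(Y,\nabla Y)$ solves linear ordinary differential equations with smooth coefficients along the normal geodesics, so $Y$ is smooth up to the boundary. By uniqueness, $Y$ vanishes on an open part of every boundary component.

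On $\partial N$, write $Y=Y^T+\varphi\nu$. We have
\[
\Lie_{Y^T}g^T=-2\varphi A,\qquad A'=\Lie_{Y^T}A-\nabla^2\varphi+O(|\varphi|).
\]
The first equation expresses $\nabla^2Y^T$ through $Y^T$, $\varphi$ and $\nabla\varphi$. Together with \eqref{LG}, this shows that $q=(Y^T,\varphi)$ satisfies
\[
|\Pi^{ij}\nabla_i\nabla_jq|\le C(|q|+|\nabla q|).
\]
Aronszajn's unique continuation theorem \cite{Aronszajn} gives $Y=0$ on all of $\partial N$. Now $\beta h=0$ and \eqref{GAUGE} imply $Y=0$, which contradicts $h\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MR}(b)]
Apply Lemmas \ref{COLLAR} and \ref{NECK} with a sufficiently small parameter in place of $\eta$. The first Dirichlet eigenvalue does not decrease when we pass to a subdomain, so $N=M_2$ satisfies the hypotheses of Lemma \ref{KER}. For small $t>0$, the metric $(F_t\circ\Psi)^*g$ on $M$ has $\Pi<0$ and satisfies the required estimate. By Lemmas \ref{KER} and \ref{IFT}, all nearby smooth boundary metrics are attained.
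\end{proof}

\section{An Example of Non-Existence}
We finish by showing that the dimension restriction in Theorems \ref{MR}(b) and \ref{AT} is necessary. Let $M=\mathbb S^2\times[0,1]$ and $\lambda\le0$, and suppose that $g$ solves \eqref{EE} with $\Pi<0$. In dimension three, $g$ has constant curvature, and $\Pi<0$ is equivalent to $A<0$. The developing map immerses each boundary sphere as a locally strictly convex surface in Euclidean or hyperbolic space. Such a surface is embedded and bounds a convex ball \cite{dCW}, and a collar of the boundary of $M$ lies on its outer side. Attaching the two balls gives a metric of constant non-positive curvature on $\mathbb S^3$, which is impossible. The same argument shows that Theorem \ref{AT} fails for $X=\mathbb S^3$ and $\lambda\le0$.

\begin{remark}
The sign of $\Pi$ in Theorem \ref{MR}(b) cannot be reversed in general. If $\Pi>0$, the boundary has positive mean curvature. When $\lambda\ge0$, this forces $\partial M$ to be connected \cite{Lawson}, so it is impossible on the cylinders $G/H\times[0,1]$.
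\end{remark}

\end{document}
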